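# A REAL-VARIABLE PROOF OF THE ASYMPTOTIC RIGIDITY OF SCALING RATIOS FOR CRITICAL CIRCLE MAPPINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of de Faria's theorem that two smooth critical circle mappings with the same rotation number of bounded type have asymptotically the same scaling ratios and are conjugate by a symmetric homeomorphism. The only dynamical result assumed is the Herman–Świątek theorem on quasisymmetric linearization. We show that a certain quadratic expression in the cross-ratio distortion of the conjugacy is conserved by the dynamics. The critical point contributes a positive amount to it at every scale at which the conjugacy is not linear, so these contributions must be summable. No renormalization operator, complex bounds or quasiconformal mappings are used, and the proof works for every real critical exponent greater than one.

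## Introduction

The small-scale geometry of a circle homeomorphism with one critical point is expected to depend on just two numbers, the rotation number and the critical exponent. This was observed numerically in the early 1980s, and a conjectural explanation by renormalization was given in [FKS] and [ORSS]. De Faria [dF] proved it for cubic critical points and rotation numbers of bounded type. His proof adapts Sullivan's theory [S] to holomorphic commuting pairs, and ends with a contraction argument in the Teichmüller space of a Riemann surface lamination.

That theorem has since been reproved and strengthened. Yampolsky obtained complex bounds and rigidity of towers for all irrational rotation numbers ([Ya₁], [Ya₂]). De Faria and de Melo obtained an exponential rate of convergence from McMullen's theory of towers ([dFM₁], [dFM₂], [McM]). Smooth rigidity for mappings of finite smoothness is proved in [GdM] and [GMdM]. All the proofs known to us have four stages: a reduction to analytic mappings, complex a-priori bounds, the construction of a quasiconformal conjugacy, and a rigidity or contraction theorem for the resulting holomorphic systems. They need the exponent to be an odd integer. Gorbovickis and Yampolsky [GY] reached exponents close to odd integers by a perturbation argument.

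In this paper we prove de Faria's theorem without any of these four stages. Let us fix the terminology. Let $\mathbb T=\mathbb R/\mathbb Z$, let $\ell>1$ be real, and put $Q(x)=x|x|^{\ell-1}$. A *critical circle mapping of exponent $\ell$* is an orientation-preserving homeomorphism $f$ of $\mathbb T$ which is a local $C^3$ diffeomorphism except at one point $c$, near which
$$f=\psi_2\circ Q\circ\psi_1 .$$
Here $\psi_1,\psi_2$ are increasing local $C^3$ diffeomorphisms and $\psi_1(c)=0$. The mappings considered in [dF] have $\ell=3$.

An irrational number has *bounded type* if the entries of its continued fraction are bounded. Let $q_n$ be the denominators of the convergents of the rotation number of $f$, and let $I_n$ be the short arc from $c$ to $f^{q_n}(c)$. The *scaling ratios* of $f$ are the numbers $s_n(f)=|I_{n+1}|/|I_n|$.

**Theorem A.** *Let $f$ and $g$ be critical circle mappings with the same exponent $\ell>1$ and the same irrational rotation number of bounded type. Then*
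$$\lim_{n\to\infty}\frac{s_n(f)}{s_n(g)}=1 .$$

Combined with the existence of a fixed point of renormalization [EE], this gives golden mean universality.

**Corollary.** *For $\ell=3$ and rotation number $(\sqrt5-1)/2$, the ratios $s_n(f)$ converge to a limit which does not depend on $f$.*

The second form of the theorem concerns the conjugacy. An increasing homeomorphism $h$ of $\mathbb T$ is *quasisymmetric* if the ratios
$$\frac{h(x+t)-h(x)}{h(x)-h(x-t)},\qquad t>0,$$
are bounded away from $0$ and $\infty$. It is *symmetric* if they tend to $1$ as $t\to0$, uniformly in $x$.

**Theorem B.** *Under the hypotheses of Theorem A, the conjugacy between $f$ and $g$ which matches their critical points is symmetric.*

For $\ell=3$ these are Theorems A and B of [dF]. For exponents far from the odd integers we know of no earlier proof. Like [dF], we obtain no rate of convergence, so we do not recover the later results on smooth conjugacy.

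The idea is as follows. Let $h$ be the conjugacy, and let
$$\beta(x,y)=\log\frac{h(x)-h(y)}{x-y}.$$
The formal expression $\iint\beta\,\partial_x\partial_y\beta$ does not depend on the parametrization of the circle, so it is unchanged when $(x,y)$ is replaced by $(f(x),f(y))$. On the other hand, the conjugacy equation tells us how $\beta$ changes under this substitution. The smooth parts of $f$ and $g$ alter the expression by a finite amount. The power law $Q$ alters it by a sum of terms of one sign, one for each scale around the critical point. These terms must therefore tend to zero. The formal expression may be infinite, but a finite-difference version of it is exactly conserved, and this is what we use.

The kernel $\partial_x\partial_y\log\frac{f(x)-f(y)}{x-y}$ is the familiar density of cross-ratio distortion; see [S], [MS, Ch. IV] and [EdF]. The formal expression above is a renormalized analogue of Bonahon's intersection number of two Liouville currents [Bo], and is a relative of Douglas's functional [Do]. For related energies of circle homeomorphisms see [FVW]. No result about these functionals is needed. We have not found the conservation law of section II or the positivity of section III in the literature.

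Section I contains the elementary estimates. In section II we prove the conservation law. In section III we evaluate it near the critical point and conclude that $h$ is asymptotically linear there. Theorems A and B are deduced in section IV.

## I. Quasisymmetry and the distortion kernel

Fix $f$ and $g$ as in Theorem A, with rotation number $\rho$. Unless otherwise stated, constants $C$ and terms $O(1)$ depend only on $f$ and $g$.

The conclusions of both theorems are unaffected by $C^3$ changes of coordinates. Since the critical point and the critical value are distinct, we may use $\psi_1$ as a chart at the first and $\psi_2^{-1}$ as a chart at the second. Thus we assume that both critical points are at $0$ and that, for some $0<x_0\le1/8$,
$$f(x)=f(0)+Q(x),\qquad g(x)=g(0)+Q(x)\qquad(|x|\le x_0).\tag{1}$$

We use the following classical form of the real a-priori bounds.

**Theorem I.1 (Herman, Świątek).** *If the rotation number $\rho$ of a critical circle mapping $f$ is an irrational of bounded type, there is a quasisymmetric homeomorphism $\varphi_f$ of $\mathbb T$ with $\varphi_f(0)=0$ and $f(\varphi_f(\theta))=\varphi_f(\theta+\rho)$.*

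See [H], [Sw₁], [Sw₂], and for arbitrary real exponents [EdF] and [dFG, Theorem 7.4]. The proof is a real-variable argument based on Świątek's cross-ratio inequality.

Put $h=\varphi_g\circ\varphi_f^{-1}$, so that $h\circ f=g\circ h$ and $h(0)=0$. Let $\|x\|$ be the distance from $x$ to $0$ in $\mathbb T$. By the standard power estimate for quasisymmetric maps [He, Ch. 10–11], there is $0<\kappa<1$ with the following property. If $H$ is one of $\varphi_f,\varphi_g,h$ or their inverses, then for distinct points $a,b,b'$,
$$\frac{\|Ha-Hb\|}{\|Ha-Hb'\|}\le C\max(t^\kappa,t^{1/\kappa}),\qquad t=\frac{\|a-b\|}{\|a-b'\|}.\tag{2}$$
In particular, if $t_n\downarrow0$ and $y_n\in\mathbb T$, then the *blow-ups*
$$x\mapsto\frac{h(y_n+t_nx)-h(y_n)}{h(y_n+t_n)-h(y_n)}$$
have a subsequence converging locally uniformly to an increasing homeomorphism of $\mathbb R$.

For $z=(x,y)\in\mathbb T^2$ we write
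$$|z|=\max(\|x\|,\|y\|),\qquad d(z)=\min(\|x\|,\|y\|,\|x-y\|).$$
Applying (2) to the three points $0,x,y$, we get
$$\frac{|z'|}{d(z')}\le C\Big(\frac{|z|}{d(z)}\Big)^{1/\kappa},\qquad z'=(Hx,Hy).\tag{3}$$

Fix a smooth even function $L$ on $\mathbb T\setminus\{0\}$ with $L(x)=\log\|x\|$ for $\|x\|\le1/4$. For any homeomorphism $H$ of $\mathbb T$ let
$$\gamma_H(x,y)=L(Hx-Hy)-L(x-y).$$
We also put
$$\omega_f(x,y)=L(x-y)+L(fx-fy)-\frac{\ell+1}{2}\big(L(x)+L(y)\big),$$
and define $\omega_g$ in the same way. The last term makes $\omega_f$ scale invariant near the origin.

**Lemma I.2.** *The function $\gamma_f$ extends continuously to $\mathbb T^2\setminus\{0\}$ and has a continuous mixed derivative $S_f=\partial_x\partial_y\gamma_f$ there. Moreover:*

*(a) $|S_f(z)|\le C|z|^{-2}$;*

*(b) $\gamma_f(z)=(\ell-1)\log|z|+O(1)$;*

*(c) $|\omega_f(z)|\le C\big(1+\log(|z|/d(z))\big)$.*

*Proof.* Off the diagonal the first assertion holds because $f$ is $C^1$. Near a point of the diagonal other than the origin,
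$$\gamma_f(x,y)=\log\int_0^1f'(y+t(x-y))\,dt,$$
which is $C^2$. For $0<|z|\le x_0$ we have, by (1),
$$\gamma_f=\log\frac{Qx-Qy}{x-y},\qquad S_f=\frac{Q'(x)Q'(y)}{(Qx-Qy)^2}-\frac1{(x-y)^2}.\tag{4}$$
Thus $e^{\gamma_f}$ and $S_f$ are homogeneous there, of degrees $\ell-1$ and $-2$. This gives (a) and (b). From (b),
$$\omega_f=2\log\frac{\|x-y\|}{|z|}-\frac{\ell+1}2\log\frac{\|x\|\,\|y\|}{|z|^2}+O(1),$$
which gives (c). ∎

If the rectangle $[a,a']\times[b,b']$ misses the origin, it follows that
$$\gamma_f(a',b')-\gamma_f(a,b')-\gamma_f(a',b)+\gamma_f(a,b)=\int_a^{a'}\!\!\int_b^{b'}S_f\,dy\,dx.\tag{5}$$

We compare $f$ with $g$ by means of the function
$$\Psi(x,y)=\omega_g(hx,hy)-\omega_f(x,y).$$
By Lemma I.2(c) and (3),
$$|\Psi(z)|\le C\big(1+\log(|z|/d(z))\big).\tag{6}$$

Most of our error terms will have the following form.

*Definition 1.* A family of functions $E_\delta$ on $\mathbb T^2$ is *negligible* if there are $a,C>0$, independent of $\delta$, such that $E_\delta(z)=0$ for $|z|<\delta/C$ and
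$$|E_\delta(z)|\le C\Big(\frac{\delta}{|z|}\Big)^a\Big(\frac{|z|}{d(z)}\Big)^{1/2}\quad\text{elsewhere.}$$

**Lemma I.3.** *If $E_\delta$ is negligible, then $\iint|E_\delta S_f|\,dx\,dy$ is bounded as $\delta\to0$.*

*Proof.* The integral of $d(z)^{-1/2}$ over the shell $t\le|z|\le2t$ is at most $Ct^{3/2}$. By Lemma I.2(a), this shell contributes at most $C(\delta/t)^a$. Now sum over the dyadic shells outside $|z|<\delta/C$. ∎

## II. The conservation law

For small $\delta>0$ define
$$J_{f,g}(\delta)=\iint_{|z|\ge\delta}\Psi\,S_f\,dx\,dy .$$
Define $J_{g,f}$ by exchanging $f$ with $g$ and replacing $h$ by $h^{-1}$. The estimates above only give $J_{f,g}(\delta)=O(\log(1/\delta))$. The dynamics forces a cancellation.

**Theorem II.1.** *As $\delta\to0$, we have $J_{f,g}(\delta)+J_{g,f}(h(\delta))=O(1)$.*

We work in the linearizing coordinates $w=(\theta,\theta')$. Let $\Phi_f=\varphi_f\times\varphi_f$ and $\Phi_g=\varphi_g\times\varphi_g$, and put
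$$\psi=\Psi\circ\Phi_f=\omega_g\circ\Phi_g-\omega_f\circ\Phi_f .$$
By (3) and (6), $|\psi(w)|\le C(1+\log(|w|/d(w)))$. Hence *the mean square of $\psi$ over $\{|w|\le t\}$ is bounded independently of $t$.*

For small $\varepsilon>0$ consider the mixed difference
$$\begin{aligned}Du(\theta,\theta')={}&u(\theta+\varepsilon,\theta'+\varepsilon)-u(\theta-\varepsilon,\theta'+\varepsilon)\\&-u(\theta+\varepsilon,\theta'-\varepsilon)+u(\theta-\varepsilon,\theta'-\varepsilon).\end{aligned}$$
The operator $D$ is self-adjoint on $L^2(\mathbb T^2)$, commutes with translations, and annihilates functions of one variable. Brackets will denote the inner product of $L^2(\mathbb T^2,d\theta\,d\theta')$.

**Lemma II.2.** *For every $\varepsilon$, we have $\langle\psi,D(\gamma_f\circ\Phi_f)\rangle=\langle\psi,D(\gamma_g\circ\Phi_g)\rangle$.*

*Proof.* Let
$$\beta(\theta,\theta')=L(\varphi_g\theta-\varphi_g\theta')-L(\varphi_f\theta-\varphi_f\theta'),\qquad \beta^*(\theta,\theta')=\beta(\theta+\rho,\theta'+\rho).$$
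By (2), these functions have at most logarithmic singularities along the diagonal, so they belong to $L^2$. The equations of Theorem I.1 for $f$ and $g$ give
$$\beta^*-\beta=\gamma_g\circ\Phi_g-\gamma_f\circ\Phi_f .$$
They also show that $\beta^*+\beta-\psi$ is a function of $\theta$ plus a function of $\theta'$, so that $D\psi=D(\beta^*+\beta)$. Therefore
$$\langle\psi,D(\beta^*-\beta)\rangle=\langle D(\beta^*+\beta),\beta^*-\beta\rangle=\langle D\beta^*,\beta^*\rangle-\langle D\beta,\beta\rangle .$$
The right-hand side is zero, because $\beta^*$ is a translate of $\beta$. ∎

It remains to compare the two sides of this identity with the integrals $J$. Let $Au(w)$ be the mean of $u$ over the square $w+[-\varepsilon,\varepsilon]^2$, and put $\alpha=\kappa/2$.

**Lemma II.3.** *We have $|A\psi(w)-\psi(w)|\le C(\varepsilon/d(w))^{\alpha}$.*

*Proof.* The function $\psi$ is a linear combination of the functions $\lambda(\theta,\theta')$, $\lambda(\theta,0)$ and $\lambda(\theta',0)$, where $\lambda(\theta,\theta')=L(H\theta-H\theta')$ and $H$ is one of
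$$\varphi_f,\qquad\varphi_g,\qquad\varphi_f(\cdot+\rho),\qquad\varphi_g(\cdot+\rho).$$
Each of these maps satisfies (2). We have
$$|L(a)-L(b)|\le C\log\Big(1+\frac{\|a-b\|}{\min(\|a\|,\|b\|)}\Big),$$
and $\log(1+C\max(t^\kappa,t^{1/\kappa}))\le C't^\alpha$ for all $t>0$. So (2) gives, for $\|\theta_1-\theta\|\le\varepsilon$,
$$|\lambda(\theta_1,\theta')-\lambda(\theta,\theta')|\le C\varepsilon^\alpha\big(\|\theta-\theta'\|^{-\alpha}+\|\theta_1-\theta'\|^{-\alpha}\big).$$
The same holds in the second variable. Change one variable at a time, and average. Since $\alpha<1$, the mean of $\|\cdot\|^{-\alpha}$ over an interval centered at $a$ is at most $C\|a\|^{-\alpha}$. The three types of terms therefore contribute at most $C\varepsilon^\alpha$ times $\|\theta-\theta'\|^{-\alpha}$, $\|\theta\|^{-\alpha}$ and $\|\theta'\|^{-\alpha}$, respectively. ∎

**Lemma II.4.** *If $\delta=\varphi_f(\varepsilon)$, then*
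$$(2\varepsilon)^{-2}\langle\psi,D(\gamma_f\circ\Phi_f)\rangle=J_{f,g}(\delta)+O(1).$$

*Proof.* We split the inner product at $|w|=3\varepsilon$. By Lemma I.2(b) and (2),
$$\gamma_f(\Phi_f(w))-(\ell-1)\log\delta=O\big(1+|\log(|w|/\varepsilon)|\big).$$
Since $D$ annihilates constants, $D(\gamma_f\circ\Phi_f)$ has bounded mean square over $\{|w|\le3\varepsilon\}$. So does $\psi$. By the Cauchy–Schwarz inequality, this square contributes $O(1)$.

For $|w|>3\varepsilon$, formula (5) shows that $D(\gamma_f\circ\Phi_f)(w)$ is the integral of $S_f$ over $\Phi_f(w+[-\varepsilon,\varepsilon]^2)$. Let $\psi^\circ$ equal $\psi$ for $|w|>3\varepsilon$ and $0$ elsewhere. By Fubini's theorem, the remaining contribution is
$$\iint A\psi^\circ(\Phi_f^{-1}z)\,S_f(z)\,dx\,dy .$$
By Lemma I.3, it now suffices to show that
$$E_\delta(z)=A\psi^\circ(w)-\Psi(z)\mathbf 1_{\{|z|\ge\delta\}},\qquad w=\Phi_f^{-1}z,$$
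is negligible.

The first term vanishes for $|w|\le2\varepsilon$. Hence, by (2), $E_\delta(z)=0$ for $|z|<\delta/C$.

Suppose next that $|w|\le4\varepsilon$ or $|z|<\delta$. Then $|w|\le C\varepsilon$ and $|z|\le C\delta$. The first term is bounded, by the mean square estimate for $\psi$, and the second satisfies (6). This gives the bound in Definition 1.

In the remaining region $E_\delta(z)=A\psi(w)-\psi(w)$. Lemma II.3, together with (2) and (3) for $\varphi_f^{-1}$, gives
$$|E_\delta(z)|\le C\Big(\frac{\varepsilon}{|w|}\Big)^{\alpha}\Big(\frac{|w|}{d(w)}\Big)^{\alpha}\le C\Big(\frac\delta{|z|}\Big)^{\alpha\kappa}\Big(\frac{|z|}{d(z)}\Big)^{1/2}.\qquad∎$$

*Proof of Theorem II.1.* Exchanging $f$ and $g$ replaces $\psi$ by $-\psi$, and replaces $\delta$ by $\varphi_g(\varepsilon)=h(\delta)$. Apply Lemma II.4 to both ordered pairs and add. The left-hand sides cancel by Lemma II.2. ∎

## III. Positivity at the critical point

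The goal of this section is the following theorem.

**Theorem III.1.** *As $\delta\downarrow0$, we have $h(\delta x)/h(\delta)\to x$ locally uniformly on $\mathbb R$.*

We shall write $J_{f,g}$ as the sum of two non-negative terms and a boundary term. The boundary term changes sign when $f$ and $g$ are exchanged.

Choose $x_1=e^{2\sigma_0}\le x_0$ so that $h([-x_1,x_1])\subseteq[-x_0,x_0]$. For $s\le\sigma_0$ define increasing functions $h_+,h_-$ by
$$h(\pm e^{2s})=\pm e^{2h_\pm(s)},$$
and put $v_\pm(s)=h_\pm(s)-s$. From (2) we get
$$|v_+(s)-v_-(s)|\le C,\qquad |v_\pm(s)-v_\pm(t)|\le C\big(|s-t|^\kappa+|s-t|\big).\tag{7}$$

For $a>0$ let
$$k_a(r)=\frac{a^2}{\sinh^2ar},\qquad m_a(r)=\frac{a^2}{\cosh^2ar},$$
and put
$$\begin{aligned}K&=k_\ell-k_1,&\qquad U(r)&=\log|4\sinh r\,\sinh\ell r|,\\ M&=m_\ell-m_1,& V(r)&=\log(4\cosh r\,\cosh\ell r).\end{aligned}$$
These four functions are even. Both $K$ and $M$ are bounded and are $O(e^{-2|r|})$. We also have
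$$U''=-(k_1+k_\ell),\qquad V''=m_1+m_\ell .$$

Let $|x|=e^{2s}$ and $|y|=e^{2t}$ be at most $x_0$, and let $r=s-t$. Substitution in (1) and (4) gives
$$\begin{aligned}\omega_f&=U(r),& S_f\,|dx\,dy|&=K(r)\,ds\,dt&&\text{if }xy>0,\\ \omega_f&=V(r),& S_f\,|dx\,dy|&=M(r)\,ds\,dt&&\text{if }xy<0.\end{aligned}\tag{8}$$
The same formulas hold for $g$. The next two lemmas are the source of the positivity.

**Lemma III.2.** *For each $r\ne0$, the function*
$$F(r,u)=K(r)U(u)+M(r)V(u)$$
*is strictly convex in $u$ on each of the half-lines $u>0$ and $u<0$.*

*Proof.* We have
$$\partial_u^2F=(k_1-k_\ell)(r)\,(k_1+k_\ell)(u)-(m_1-m_\ell)(r)\,(m_1+m_\ell)(u).$$
The function $k_a(r)$ is strictly decreasing in $a$, and so is $k_a(r)-m_a(r)=k_{2a}(r)$. Hence $k_1-k_\ell>\max(0,m_1-m_\ell)$. Since $k_1+k_\ell>m_1+m_\ell>0$, it follows that $\partial_u^2F>0$. ∎

**Lemma III.3.** *The Fourier transforms of $M$ and $V''$ are continuous and strictly positive.*

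*Proof.* We have
$$\widehat m_a(\xi)=\int m_a(r)e^{-i\xi r}dr=\frac{\pi\xi}{\sinh(\pi\xi/2a)},\qquad\widehat m_a(0)=2a .$$
This is positive and strictly increasing in $a$. ∎

Let $W(r)=\partial_uF(r,u)|_{u=r}$. This function is odd, and $|rW(r)|\le Ce^{-|r|}$. Write
$$F(r,u)-F(r,r)=W(r)(u-r)+B(r,u).\tag{9}$$
By Lemma III.2, if $ru>0$ then $B(r,u)\ge0$, with equality only for $u=r$.

Let $\chi$ be the signed indicator function of the region between the graphs of $h_-$ and $h_+$:
$$\chi(s,u)=\mathbf 1_{\{u<h_+(s)\}}-\mathbf 1_{\{u<h_-(s)\}}\quad(s\le\sigma_0),\qquad\chi(s,u)=0\quad(s>\sigma_0).$$
Given $\delta=e^{2\sigma}<x_1$, let $T=[\sigma,\sigma_0]$ and $\chi_T(s,u)=\mathbf 1_T(s)\chi(s,u)$. Define
$$\mathcal B(\delta)=\sum_\pm\iint_{T^2}B\big(s-t,\,h_\pm(s)-h_\pm(t)\big)\,ds\,dt,$$
$$\mathcal N(\delta)=\frac1{4\pi^2}\iint_{\mathbb R^2}\widehat M(\xi)\,\widehat{V''}(\eta)\,|\widehat{\chi_T}(\xi,\eta)|^2\,d\xi\,d\eta .$$
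Both quantities are non-negative.

**Proposition III.4.** *There is a constant $b$, depending only on $\ell$, such that*
$$J_{f,g}(\delta)=\mathcal B(\delta)+\mathcal N(\delta)-b\log\frac{h(\delta)}\delta+O(1).$$

*Proof.* We first restrict the integral $J_{f,g}(\delta)$ to the set $\delta\le|x|,|y|\le x_1$. The region $|z|>x_1$ contributes $O(1)$, by (6). On the region $\min(|x|,|y|)<\delta\le|z|$ we have $d(z)<\delta$, so (6) gives
$$|\Psi|\le C\Big(\frac{|z|}{d(z)}\Big)^{1/4}\le C\Big(\frac\delta{|z|}\Big)^{1/4}\Big(\frac{|z|}{d(z)}\Big)^{1/2}.$$
This part is negligible, and also contributes $O(1)$.

Now use (8) in the four quadrants. Up to $O(1)$, $J_{f,g}(\delta)$ is the integral over $T^2$ of
$$\sum_\pm\Big(K(r)\big[U(h_\pm s-h_\pm t)-U(r)\big]+M(r)\big[V(h_\pm s-h_\mp t)-V(r)\big]\Big),$$
where $r=s-t$. By the fundamental theorem of calculus,
$$\sum_\pm V(h_\pm s-h_\mp t)=\sum_\pm V(h_\pm s-h_\pm t)+\int_{h_-s}^{h_+s}\!\!\int_{h_-t}^{h_+t}V''(u-u')\,du'\,du .$$
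The last term contributes
$$\int_{\mathbb R^4}M(s-t)\,V''(u-u')\,\chi_T(s,u)\,\chi_T(t,u')\,ds\,du\,dt\,du',$$
which equals $\mathcal N(\delta)$ by Plancherel's theorem. The other terms add up to
$$\sum_\pm\big[F(r,h_\pm s-h_\pm t)-F(r,r)\big].$$
By (9), their integral is
$$\mathcal B(\delta)+\sum_\pm\iint_{T^2}W(s-t)\big(v_\pm(s)-v_\pm(t)\big)\,ds\,dt .$$

The last integrals converge absolutely, by (7). For $v=v_\pm$ and $0<r<|T|$, another use of (7) gives
$$\begin{aligned}\int_\sigma^{\sigma_0-r}\big(v(t+r)-v(t)\big)dt&=\int_{\sigma_0-r}^{\sigma_0}v-\int_\sigma^{\sigma+r}v\\&=r\big(v(\sigma_0)-v(\sigma)\big)+O\big(r(1+r)\big).\end{aligned}$$
Since $W$ is odd, it follows that
$$\iint_{T^2}W(s-t)\big(v(s)-v(t)\big)\,ds\,dt=2\big(v(\sigma_0)-v(\sigma)\big)\int_0^{|T|}rW(r)\,dr+O(1).$$
Put $b=2\int_0^\infty rW(r)\,dr$. The tail of this integral beyond $|T|$ is $O(e^{-|T|})$, while $|v(\sigma)|\le C(1+|T|)$. So the last expression equals $-b\,v(\sigma)+O(1)$. Finally, $v_+(\sigma)+v_-(\sigma)=\log(h(\delta)/\delta)+O(1)$ by (7). ∎

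*Proof of Theorem III.1.* Apply Proposition III.4 to $J_{f,g}(\delta)$ and to $J_{g,f}(h(\delta))$, and add. The two logarithmic terms cancel, and the four other terms are non-negative. By Theorem II.1,
$$\mathcal B(\delta)\le C\quad\text{and}\quad\mathcal N(\delta)\le C\qquad\text{for all small }\delta.\tag{10}$$

Take any sequence $\delta_n=e^{2\sigma_n}\to0$ along which $h(\delta_nx)/h(\delta_n)$ converges locally uniformly to a homeomorphism of $\mathbb R$. We must show that the limit is the identity. In logarithmic coordinates,
$$h_\pm(s+\sigma_n)-h_+(\sigma_n)\to\eta_\pm(s),$$
where $\eta_\pm$ are increasing homeomorphisms of $\mathbb R$ and $\eta_+(0)=0$.

By (10), the non-negative functions $B(s-t,h_\pm s-h_\pm t)$ are integrable over $(-\infty,\sigma_0]^2$. Their integrals over the translates by $(\sigma_n,\sigma_n)$ of any fixed square therefore tend to zero. By Fatou's lemma,
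$$B(s-t,\eta_\pm s-\eta_\pm t)=0\quad\text{almost everywhere.}$$
Hence $\eta_\pm$ are translations: $\eta_+(s)=s$ and $\eta_-(s)=s+e$ for some real number $e$.

To see that $e=0$, fix a Schwartz function $G\ge0$ on $\mathbb R^2$ with $\int G=1$ and with $\widehat G$ of compact support. By Lemma III.3 and (10),
$$\|G*\chi_T\|_{L^2}^2\le C\mathcal N(\delta)\le C .$$
Letting $\delta\to0$ and using Fatou's lemma, we find that $G*\chi\in L^2(\mathbb R^2)$. So the translates
$$(G*\chi)(s+\sigma_n,\,u+h_+(\sigma_n))$$
tend to zero in $L^2$ on compact sets. By dominated convergence, they also tend pointwise to $G*\chi_\infty$, where
$$\chi_\infty(s,u)=\mathbf 1_{\{u<s\}}-\mathbf 1_{\{u<s+e\}} .$$
Thus $G*\chi_\infty=0$. Since $G\ge0$ and $\chi_\infty$ does not change sign, this forces $e=0$. ∎

## IV. Proofs of Theorems A and B

*Proof of Theorem A.* Let $c_n=f^{q_n}(0)=\varphi_f(q_n\rho)$, regarded as a small real number. Then $g^{q_n}(0)=h(c_n)$. Since $\rho$ has bounded type, the ratios $\|q_{n+1}\rho\|/\|q_n\rho\|$ stay in a compact subset of $(0,\infty)$. By (2), so do the ratios $|c_{n+1}|/|c_n|$. Theorem III.1 with $\delta=|c_n|$ now gives
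$$\frac{s_n(g)}{s_n(f)}=\frac{|h(c_{n+1})|/|h(c_n)|}{|c_{n+1}|/|c_n|}\longrightarrow1 .\qquad∎$$

*Proof of the Corollary.* Eckmann and Epstein [EE] constructed an analytic commuting pair, with cubic critical point and golden mean rotation number, which is fixed by renormalization. Its closest returns form a geometric sequence. The standard glueing procedure (see [GY, §2]) turns this pair into a critical circle mapping $g$, whose rotation number is the golden mean for a suitable orientation. The closest returns of $g$ are those of the pair, read in a smooth chart. Hence $s_n(g)$ converges, and Theorem A applies. ∎

To prove Theorem B we carry a small interval to the critical point, with little distortion of cross-ratios on the way. We use two elementary properties of a rotation of bounded type:

- $\|k\rho\|\ge1/(Ck)$ for all $k\ge1$;
- every forward orbit meets any given arc of length $t$ within time $C/t$.

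For a quadruple $X=(a,a',b,b')$ of distinct points and a homeomorphism $H$, let
$$\Delta_H(X)=\gamma_H(a',b')-\gamma_H(a,b')-\gamma_H(a',b)+\gamma_H(a,b).$$
When $X$ and $HX$ have small diameter, this is the logarithm of the factor by which $H$ multiplies the cross-ratio
$$\frac{|a'-b'|\,|a-b|}{|a-b'|\,|a'-b|}.$$
It satisfies the chain rule $\Delta_{H'\circ H}(X)=\Delta_{H'}(HX)+\Delta_H(X)$.

**Lemma IV.1.** *Let $R$ be large, and let $Y\subset\mathbb T$ be a closed arc whose length $\tau$ is such that $R\tau$ is small. Let $j\ge0$ be the first time at which $Y+j\rho$ meets $[-R\tau,R\tau]$. Then, for every quadruple $X$ in $\varphi_f(Y)$,*
$$|\Delta_h(X)-\Delta_h(f^jX)|\le CR^{-\kappa}.$$

*Proof.* We have $j\le C/(R\tau)$. If $R$ is large, it follows that $\|k\rho\|>\tau$ for $0<k<j$. So the arcs $Y_i=\varphi_f(Y+i\rho)$, $0\le i<j$, are pairwise disjoint.

Put $\delta=\varphi_f(R\tau)$, and let $x\in Y_i$ with $i<j$. Then $\|\varphi_f^{-1}x\|\ge R\tau$. By (2), $\|x\|\ge\delta/C$ and
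$$\frac{|Y_i|}{\|x\|}\le C\Big(\frac{\tau}{\|\varphi_f^{-1}x\|}\Big)^\kappa\le CR^{-\kappa}\Big(\frac\delta{\|x\|}\Big)^{\kappa^2}.$$
By (5) and Lemma I.2(a),
$$|\Delta_f(f^iX)|\le\iint_{Y_i\times Y_i}|S_f|\le C\int_{Y_i}\frac{|Y_i|}{\|x\|^2}\,dx .$$
Summing over the disjoint arcs $Y_i$, we obtain
$$|\Delta_{f^j}(X)|\le CR^{-\kappa}\int_{\|x\|\ge\delta/C}\Big(\frac\delta{\|x\|}\Big)^{\kappa^2}\frac{dx}{\|x\|}\le CR^{-\kappa}.$$
The quadruple $hX$ lies in $\varphi_g(Y)$, so the same argument gives $|\Delta_{g^j}(hX)|\le CR^{-\kappa}$. Finally, the chain rule applied to $h\circ f^j=g^j\circ h$ gives
$$\Delta_h(f^jX)-\Delta_h(X)=\Delta_{g^j}(hX)-\Delta_{f^j}(X).\qquad∎$$

*Proof of Theorem B.* Suppose that the blow-ups of $h$ at points $y_n$ and scales $t_n\downarrow0$ converge to a homeomorphism $H$ of $\mathbb R$. It suffices to show that $H$ is the identity. Indeed, by compactness, the values of the blow-ups at $-1$ then tend to $-1$ uniformly as the scale tends to zero, and this says that $h$ is symmetric.

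Fix a quadruple $X$ in $\mathbb R$ and a large number $R$, and let $X_n=y_n+t_nX$. Apply Lemma IV.1 to the smallest arc containing $\varphi_f^{-1}(X_n)$. Let $\tau_n$ be its length, let $j_n$ be the corresponding time, and put $\delta_n=\varphi_f(R\tau_n)$. Then $\delta_n\to0$.

By (2), the points of $\varphi_f^{-1}(X_n)$ are at mutual distances at least $\tau_n/C_1$, where $C_1$ depends on $X$ but not on $n$. Their translates by $j_n\rho$ lie within $(R+1)\tau_n$ of the origin. By (2) again, the points of $f^{j_n}X_n$ lie in $[-C\delta_n,C\delta_n]$, at mutual distances at least $\delta_n/C_2$, where $C_2$ depends on $X$ and $R$ but not on $n$. Theorem III.1 therefore gives $\Delta_h(f^{j_n}X_n)\to0$. Hence
$$\limsup_{n\to\infty}|\Delta_h(X_n)|\le CR^{-\kappa}.$$

Since $R$ is arbitrary, $\Delta_h(X_n)\to0$. Thus $H$ preserves the cross-ratio of every quadruple. Sending one of the four points to infinity, we see that $H$ preserves ratios of distances. As $H$ is increasing and fixes $0$ and $1$, it is the identity. ∎
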